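\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{end}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
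\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bg}{\mathbf{g}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\title[Regularity of Ideals with Linear Syzygies]{Trimming Complexes and the Regularity of Ideals with Linear Syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use trimming complexes to construct, over any field and for any $p$, ideals generated by quadrics in $n$ variables whose resolutions are linear for $p$ steps and whose regularity is doubly exponential in a power of $n$. The ideals can be taken to be prime. This answers a question of Constantinescu, Kahle, and Varbaro, who asked whether even linear growth is possible. We also consider bounds of the form $O(d^{\varepsilon})$ for the regularity of ideals generated in degree $d$ with $p$ linear steps. We show that the logarithm of the optimal exponent $\varepsilon$ has order exactly $n/p$ when $n\geq 3(p+1)$, which answers questions of Engheta and McCullough.
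\end{abstract}

\maketitle

\section{Introduction}

Let $J$ be a homogeneous ideal of $R=k[x_1,\dots,x_n]$, where $k$ is any field, and let $t_i(R/J)$ be the largest degree in which $\Tor_i^R(R/J,k)$ is nonzero. If $J$ is generated in degrees at most $d$, then $\reg J\leq (2d)^{2^{n-2}}$ by work of Galligo, Giusti, and Caviglia--Sbarra (see \cite{CS}). The ideals of Mayr and Meyer show that doubly exponential growth does occur (see \cite{MM}, \cite{BS}), and Koh \cite{Koh} found examples generated by quadrics. In these examples the growth is already visible in $t_2(R/J)$.

One may ask what happens when the resolution starts out linear. As in \cite{DE}, say that $J$ satisfies $N_{d,p}$ if $\Tor^R_i(R/J,k)$ is concentrated in degree $d+i-1$ for $1\leq i\leq p$, and write $N_p$ for $N_{2,p}$. Constantinescu, Kahle, and Varbaro \cite[Question 1.1]{CKV} asked whether there are ideals $J_n\subseteq k[x_1,\dots,x_n]$ satisfying $N_2$ with
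\[
\lim_{n\to\infty}\frac{\reg (R/J_n)}{n}>0 .
\]
For monomial ideals the growth is at most logarithmic \cite{DHS}. The Koszul algebras of \cite[Section 6]{ACI} and the quadratic ideals that Ullery \cite{Ull} builds from pure modules satisfy $N_p$ and have regularity of order $n^{1/p}$. We know of no earlier examples with faster growth for $p\geq 2$.

A related question of Engheta, recorded in \cite{McC}, is whether the degrees of the first few syzygies give a polynomial bound on the regularity. For fixed $n$ the general bound is already polynomial in $d$, so the issue is how the degree of the polynomial depends on $n$. McCullough \cite{McC} gave a bound of degree $\lceil n/2\rceil$ in $t_1,\dots,t_{\lceil n/2\rceil}$, and asked what is possible using only $t_1,\dots,t_p$ with $2\leq p<\lceil n/2\rceil$. Ullery's examples \cite{Ull} show that the degree must be at least $(n-p-2)/p$. Strong bounds are known when $\dim R/J\leq 1$ (see \cite{EHU}, and \cite{Yang} for recent work on the Artinian case). Caviglia and De Stefani \cite{CDS} obtain bounds from a fraction of the syzygies that involve the number of generators in place of $n$.

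In this paper we answer these questions. For each $p$ we find $c>0$ such that, for all $d\geq 2$ and all large $n$, some ideal satisfying $N_{d,p}$ has
\[
t_{p+1}(R/J)\geq d^{\,2^{cn^{\theta}}},\qquad \theta=\min\Big\{1,\frac{d-1}{2p}\Big\}
\]
(see Theorem \ref{thm:main}). Thus quadrics satisfying $N_p$ can have syzygies of degree at least $2^{2^{cn^{1/(2p)}}}$ at the very next step. For $d\geq 2p+1$ the result is optimal up to the value of $c$. We also produce prime ideals satisfying $N_p$ whose regularity is not bounded by any polynomial in their degree (see Theorem \ref{thm:prime}). The failure of the Eisenbud--Goto conjecture \cite{EG}, discovered by McCullough and Peeva \cite{MP}, therefore persists under every condition $N_p$.

In the other direction, we prove that every ideal with $t_i(R/J)\leq d+i-1$ for $1\leq i\leq p<n$ satisfies
\[
\reg J\leq (n^3d)^{(1+1/p)^{n-p-1}}
\]
(see Theorem \ref{thm:upper}). For $p=\lceil n/2\rceil$ the exponent is less than $3$. On the other hand, for $n\geq 3(p+1)$ the exponent of $d$ cannot be lowered below $2^{\lfloor n/(p+1)\rfloor-2}$ (see Theorem \ref{thm:fixedn}). So the first $p$ steps give a polynomial bound of degree independent of $n$ exactly when $n/p$ is bounded.

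Our starting point is the trimming complex of VandeBogert \cite{VdB}, which resolves a subideal $J\subseteq I$ by a mapping cone on resolutions of $I$ and of $I/J$. There $I/J$ is a sum of cyclic modules. We allow an arbitrary module, as Ullery \cite{Ull} did when $I$ is a power of a linear ideal, and the main work is to find the right one. It is obtained by taking cohomology of a resolution of sheaves, as in the Kempf--Weyman method \cite{Wey} and the Eisenbud--Schreyer construction of pure resolutions \cite{ES}. We do this on an abelian variety of dimension $p$. The index theorem then keeps the resulting complex exact for $p$ steps, and the next homology module is governed by an inequality $\sum 1/u_i<1/w^2$, which has minimal solutions of doubly exponential size.

Section \ref{sec:trim} contains the version of the trimming complex that we need. Sections \ref{sec:bundles} and \ref{sec:modules} construct the modules, and Section \ref{sec:ideals} turns them into ideals. In Section \ref{sec:upper} we prove the upper bound by applying a similar cone to the torsion of general linear sections. Prime ideals are treated in Section \ref{sec:prime}.

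\section{Trimming Along a Module}\label{sec:trim}

In this section we describe how to transfer the syzygies of a module to an ideal. The results are variants of those in \cite{VdB} and \cite{Ull}, and we include the short proofs.

\begin{notation}
All polynomial rings are standard graded over $k$, and $\m$ denotes the homogeneous maximal ideal of the ring at hand. For a graded module $H$, put $\End H=\sup\{j\mid H_j\neq0\}$. For a finitely generated graded module $M$ over a polynomial ring $S$, put $t_i(M)=\End\Tor_i^S(M,k)$. Thus
\[
\reg M=\max_i\,\{t_i(M)-i\}=\max_i\,\{\End H^i_\m(M)+i\}.
\]
Computing $\Tor$ with the Koszul complex gives
\begin{equation}\label{eq:trunc}
\Tor_i^S(M_{\geq s},k)_j=\Tor_i^S(M,k)_j\qquad\text{for } j>i+s.
\end{equation}
In the same way, if new variables $y_1,\dots,y_m$ act as zero on $M$, then
\begin{equation}\label{eq:newvars}
\Tor_i^{S[y]}(M,k)=\bigoplus_{j\leq i}\Tor_j^S(M,k)\otimes_k{\textstyle\bigwedge^{i-j}}\big(k(-1)^m\big).
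\end{equation}
\end{notation}

\begin{setup}\label{set:trim}
Let $I$ be a proper homogeneous ideal of a polynomial ring $R$, let $\varphi\colon I\to N$ be a surjection of graded modules, and put $J=\Ker\varphi$. Let $(F_\bullet,\partial)$ and $(G_\bullet,\partial')$ be the minimal free resolutions of $R/I$ and $N$. Lift $\varphi$ to a morphism of complexes $q_i\colon F_{i+1}\to G_i$, $i\geq0$.
\end{setup}

\begin{prop}\label{prop:cone}
In the situation of Setup \ref{set:trim}, the ring $R/J$ has a free resolution
\[
\cdots\to F_3\oplus G_3\to F_2\oplus G_2\to \Ker q_0\oplus G_1\to R,
\]
and for $i\geq1$ there is an isomorphism of graded vector spaces
\[
\Tor_i^R(R/J,k)\cong\Ker(q_{i-1}\otimes k)\oplus\Coker(q_i\otimes k).
\]
\end{prop}

\begin{proof}
Let $C_\bullet$ be the mapping cone of $q_\bullet$, indexed so that $C_{-1}=G_0$ and $C_i=F_{i+1}\oplus G_{i+1}$ for $i\geq0$. Its only homology is $H_0(C_\bullet)=J$. By Nakayama's lemma $q_0$ is surjective, so $C_0\to C_{-1}$ is a split surjection with kernel isomorphic to $\Ker q_0\oplus G_1$. This gives the resolution. Moreover $\Tor_i^R(R/J,k)=H_{i-1}(C_\bullet\otimes k)$, and $\partial\otimes k$ and $\partial'\otimes k$ vanish.
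\end{proof}

\begin{definition}
We say that $J$ is obtained by \emph{trimming $I$ along $N$}. When $N$ is a direct sum of cyclic modules generated by the images of some of the generators of $I$, and the remaining generators map to zero, the resolution above is the iterated trimming complex of \cite{VdB}.
\end{definition}

\begin{cor}\label{cor:transfer}
Let $M$ be a finitely generated graded module over a polynomial ring $S$. Let $p\geq1$, $s\geq0$, $d\geq2$, and $m\geq1$ be integers such that
\[
t_i(M)\leq i+s\quad(0\leq i\leq p),\qquad t_{p+1}(M)>p+1+s,\qquad \dim_kM_s\leq\binom{m+d-2}{d-1}.
\]
Put $R=S[y_1,\dots,y_m]$ and $I=(y)^{d-1}$. Then there is a homogeneous ideal $J$ with $(y)^d\subseteq J\subseteq I$ such that:
\begin{enumerate}
\item $J$ satisfies $N_{d,p}$;
\item $t_{p+1}(R/J)=t_{p+1}(M)+d-1-s$;
\item $M_{\geq s}(s-d+1)$ is a direct summand of $I/J$.
\end{enumerate}
\end{cor}

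\begin{proof}
Let $N$ be the direct sum of $M_{\geq s}(s-d+1)$ and enough copies of $k(-d+1)$ to make $\dim_kN_{d-1}=\dim_kI_{d-1}$. Let the $y_i$ act as zero on $N$. By \eqref{eq:trunc} and \eqref{eq:newvars}, $N$ is generated in degree $d-1$, and over $R$ we have
\[
t_i(N)\leq d+i-1\quad(i\leq p),\qquad t_{p+1}(N)=t_{p+1}(M)+d-1-s>d+p.
\]
The $S$-module $I/(y)^d$ is free on $I_{d-1}$. Hence an isomorphism $I_{d-1}\to N_{d-1}$ extends to a surjection $I\to N$. Let $J$ be its kernel.

The ideal $I$ has a linear resolution, so $F_i$ is generated in degree $d+i-2$ for $i\geq1$. Proposition \ref{prop:cone} now gives $t_i(R/J)\leq d+i-1$ for $1\leq i\leq p$. It also gives $t_{p+1}(R/J)=t_{p+1}(N)$, because $F_{p+1}$ and $F_{p+2}$ are generated in degrees at most $d+p$. Finally, $J$ vanishes in degrees less than $d$, so $\Tor_i^R(R/J,k)$ vanishes in degrees less than $d+i-1$ for $i\geq1$.
\end{proof}

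\section{Vector Bundles on a Power of an Elliptic Curve}\label{sec:bundles}

In this section we introduce vector bundles whose tensor products have cohomology in a single degree. We then assemble them into graded sheaves with small resolutions.

\begin{setup}\label{set:bundles}
Fix $p\geq1$ and an elliptic curve $E$ over $k$ with origin $o$. Put $A=E^p$ and $\Theta=\cO_E(o)^{\boxtimes p}$. Write $z_0,z_1,\dots$ for the projections from a power of $A$ to $A$. An integer linear form in the $z_i$ defines a homomorphism to $A$. For $u,w\geq1$ put
\[
\cE_u=z_{0*}\big(z_1^*\Theta^{u-1}\otimes(z_1-z_0)^*\Theta\otimes z_0^*\Theta^{-1}\big),\qquad \cB_w=[w]_*\Theta,
\]
where the first direct image is taken from $A\times A$, and $[w]\colon A\to A$ is multiplication by $w$.
\end{setup}

On each fiber of $z_0$, the line bundle defining $\cE_u$ is a box product of line bundles of degree $u$ on $E$. So it has no higher direct images, and $\cE_u$ is locally free of rank $u^p$. The sheaf $\cB_w$ is locally free because $[w]$ is finite and flat. These are semi-homogeneous bundles in the sense of Mukai \cite{Muk}, but we need only the following facts from \cite[\S16]{Mum}.

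Let $L$ be a line bundle on an abelian variety of dimension $m$. Then $\chi(L)=(L^m)/m!$. If $\chi(L)\neq0$, then $L$ has cohomology in exactly one degree. This degree is the number of positive roots, counted with multiplicity, of the polynomial $t\mapsto\chi(L\otimes L_0^{t})$, where $L_0$ is any ample line bundle.

\begin{lemma}\label{lem:index}
Let $v_1,\dots,v_l$ be integer linear forms in $m$ variables and let $a_1,\dots,a_l\in\mathbb Z$. Let $\Phi$ be the symmetric matrix of the quadratic form $\sum a_jv_j^2$. Suppose that $\det\Phi\neq0$ and that $\Phi$ has $\nu$ negative eigenvalues. Then the line bundle $L=\bigotimes_j v_j^*\Theta^{a_j}$ on $A^m$ has cohomology only in degree $p\nu$, and this cohomology has dimension $|\det\Phi|^p$.
\end{lemma}

\begin{proof}
We may assume that $k$ is algebraically closed. Since $L$ is a $p$-fold box product on $A^m=(E^m)^p$, the K\"unneth formula reduces us to $p=1$.

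The intersection number $(v_{j_1}^*\Theta\cdots v_{j_m}^*\Theta)$ is the degree of the endomorphism $(v_{j_1},\dots,v_{j_m})$ of $E^m$. By Smith normal form this degree is $\det(v_{j_1},\dots,v_{j_m})^2$. The Cauchy--Binet formula therefore gives
\[
\chi(L)=\sum_{j_1<\dots<j_m}a_{j_1}\cdots a_{j_m}\det(v_{j_1},\dots,v_{j_m})^2=\det\Phi .
\]
For $L_0=\Theta^{\boxtimes m}$ the same computation gives $\chi(L\otimes L_0^t)=\det(\Phi+t\,\mathrm{Id})$. This polynomial has $\nu$ positive roots.
\end{proof}

\begin{prop}\label{prop:slope}
Let $w\geq 2$ be even, let $u_1,\dots,u_s$ be odd positive integers, where $s\geq0$, and let $l\in\mathbb Z$. Then
\[
\lambda=l+\frac1{w^2}-\sum_{i=1}^s\frac1{u_i}
\]
is nonzero. The bundle $\cB_w\otimes\Theta^l\otimes\cE_{u_1}\otimes\dots\otimes\cE_{u_s}$ has cohomology only in degree $0$ if $\lambda>0$, and only in degree $p$ if $\lambda<0$. In both cases the cohomology has dimension $(w^2|\lambda|u_1\cdots u_s)^p$.
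\end{prop}

\begin{proof}
The number $l-\sum1/u_i$ has odd denominator and $1/w^2$ does not, so $\lambda\neq0$. By the projection formula, the bundle has the same cohomology as $\Theta\otimes[w]^*(\Theta^l\otimes\cE_{u_1}\otimes\dots\otimes\cE_{u_s})$. By flat base change and the K\"unneth formula, the latter is $Rz_{0*}$ of the line bundle
\[
z_0^*\Theta\otimes(wz_0)^*\Theta^{l-s}\otimes\bigotimes_{i=1}^s\big(z_i^*\Theta^{u_i-1}\otimes(z_i-wz_0)^*\Theta\big)
\]
on $A^{s+1}$. The associated quadratic form is
\[
(1+lw^2)z_0^2+\sum_{i=1}^s\big(u_iz_i^2-2wz_0z_i\big)=w^2\lambda z_0^2+\sum_{i=1}^su_i\Big(z_i-\frac{w}{u_i}z_0\Big)^2 .
\]
Now apply Lemma \ref{lem:index}.
\end{proof}

For a polynomial ring $T$, a \emph{sheaf of $T$-modules} will mean a quasi-coherent, locally finitely generated, nonnegatively graded $\cO_A\otimes_kT$-module. For such a sheaf $\cV$, let $\Tor_i^T(\cV,k)$ be the Koszul homology sheaf with respect to the variables of $T$, and put $t_i(\cV)=\End\Tor_i^T(\cV,k)$. We have $t_i(\cV)<\infty$ because $A$ is Noetherian. Formulas \eqref{eq:trunc} and \eqref{eq:newvars} remain valid.

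\begin{prop}\label{prop:N}
Let $P=k[x_0,\dots,x_p]$. There are an odd integer $a\geq1$ and an integer $e\geq1$ such that
\[
\cN=\bigoplus_{j\geq0}\cN_j,\qquad\cN_j=\Theta^e\otimes\cE_{a+2j},
\]
is a sheaf of $P$-modules with $t_i(\cN)\leq i$ for all $i$, and such that $\cN_0$ is globally generated.
\end{prop}

\begin{proof}
Compose the $p$th power of the double cover $E\to\mathbb P^1$ given by $2o$ with the map $(\mathbb P^1)^p\to\mathbb P^p$ that multiplies binary linear forms. The result is a finite morphism $f\colon A\to\mathbb P^p$ with $f^*\cO(1)=\Theta^2$. Push the line bundle defining $\cE_1$ forward along $\mathrm{id}\times f$ to get a coherent sheaf $\mathcal F$ on $A\times\mathbb P^p$. The direct image of $\mathcal F(j)$ on $A$ is $\cE_{1+2j}$.

By Serre's finiteness theorem, $\bigoplus_{j\geq0}\cE_{1+2j}$ is therefore a sheaf of $P$-modules. By \eqref{eq:trunc}, its truncation at a large degree $j_0$, shifted to start in degree $0$, has $t_i\leq i$ for all $i$. Put $a=1+2j_0$. Since $\Theta$ is ample, any large $e$ will do.
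\end{proof}

Put $W=H^0(A,\cN_0)$ and $P[W]=P\otimes_k\Sym W$. The map $\cO_A\otimes W\otimes P\to\cN$ is surjective, so we may trim the ideal $(W)$ of $\cO_A\otimes P[W]$ along $\cN(-1)$. The quotient by the trimmed ideal is
\[
\cC=(\cO_A\otimes P)\oplus\cN(-1),
\]
a sheaf of $P[W]$-modules generated by $1$, with $W\cdot\cN(-1)=0$. The exact sequence $0\to\cN(-1)\to\cC\to\cO_A\otimes P\to0$ and \eqref{eq:newvars} show that $t_i(\cC)\leq i+1\leq2i$ for $i\geq1$. The advantage of $\cC$ over $\cN$ is that its tensor powers still have one generator.

\begin{setup}\label{set:cases}
Fix $a$, $e$, and $W$ as above; they depend only on $k$ and $p$. Let $(T,\cV,U,\kappa)$ be one of the following:
\[
\text{the \emph{linear case} }(P,\cN,W,1),\qquad\text{the \emph{cyclic case} }(P[W],\cC,k,2).
\]
In both cases $\cV$ is a quotient of $\cO_A\otimes U\otimes T$, each graded piece of $\cV$ is locally free, and $t_i(\cV)\leq\kappa i$ for all $i$.
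\end{setup}

\begin{prop}\label{prop:sheafres}
In the situation of Setup \ref{set:cases}, there is a resolution $\cP_\bullet\to\cV$ by sheaves of $T$-modules, possibly infinite, with $\cP_0=\cO_A\otimes U\otimes T$ and with each $\cP_i$ a finite direct sum of sheaves $\Theta^{-l}\otimes T(-j)$, where $l\geq0$ and $0\leq j\leq\kappa i$.
\end{prop}

\begin{proof}
Suppose that $\cP_{i-1}\to\dots\to\cP_0\to\cV$ has been constructed, and let $\cZ$ be the kernel of the leftmost map. The sheaves $\cP_0,\dots,\cP_{i-1}$ have no higher Koszul homology. Dimension shifting gives an exact sequence
\[
0\to\Tor_i^T(\cV,k)\to\cZ\otimes_Tk\to\cP_{i-1}\otimes_Tk .
\]
Hence $\cZ$ is generated by the coherent sheaves $\cZ_j$ with $0\leq j\leq\kappa i$. Since $\Theta$ is ample, each of these is a quotient of a finite sum of copies of some $\Theta^{-l}$ with $l\geq0$. This defines $\cP_i$.
\end{proof}

\section{Modules Whose Syzygies Jump After $p$ Steps}\label{sec:modules}

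In this section we construct the modules along which we will trim. They have few generators, and their syzygies stay in low degrees for exactly $p$ steps.

\begin{setup}\label{set:module}
Continue with Setup \ref{set:cases}, and fix an even integer $w_0\geq\max\{a,2p+2\}$. Let $r\geq2$, and let $w\geq w_0$ be even. Put $S=T^{\otimes r}$. The tensor power $\cV^{\otimes r}$ over $\cO_A$ is a sheaf of $S$-modules, where the $i$th copy of $T$ acts on the $i$th factor. Define a vector bundle and two graded $S$-modules by
\[
\cL=\cB_w\otimes\Theta^{-er},\qquad M=H^p(A,\cL\otimes\cV^{\otimes r}),\qquad K=H^0(A,\cL\otimes\cV^{\otimes r}).
\]

These modules have a finer grading, which records the degree in each copy of $P$ and, in the cyclic case, in each copy of $W$. Call $\bu=(u_1,\dots,u_r)$ \emph{admissible} if each $u_i$ is odd and at least $a$. For admissible $\bu$, the bundle $\cB_w\otimes\cE_{u_1}\otimes\dots\otimes\cE_{u_r}$ is one of the finely graded components of $\cL\otimes\cV^{\otimes r}$. Its total degree is
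\[
|\bu|=(\kappa-1)r+\sum_{i=1}^r\frac{u_i-a}2 .
\]
Write $M_\bu$ and $K_\bu$ for the corresponding components of $M$ and $K$. A variable in the $i$th copy of $P$ raises $u_i$ by $2$. In the cyclic case, the copies of $W$ annihilate these components.
\end{setup}

\begin{prop}\label{prop:support}
In the situation of Setup \ref{set:module}, $H^i(A,\cL\otimes\cV^{\otimes r})=0$ for $0<i<p$, and $K$ is the direct sum of the $K_\bu$. For admissible $\bu$,
\[
K_\bu\neq0\iff\sum_{i=1}^r\frac1{u_i}<\frac1{w^2}\iff M_\bu=0 .
\]
\end{prop}

\begin{proof}
For the components indexed by admissible tuples, apply Proposition \ref{prop:slope} with $l=0$. Other components occur only in the cyclic case. Each of them is a sum of copies of a bundle $\cB_w\otimes\Theta^{-e(r-s)}\otimes\cE_{u_1}\otimes\dots\otimes\cE_{u_s}$ with $s<r$ and all $u_i$ odd. Here $\lambda\leq-1+1/w^2<0$, so there is cohomology only in degree $p$.
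\end{proof}

\begin{prop}\label{prop:complex}
In the situation of Setup \ref{set:module}, there is a complex $G_\bullet$ of finitely generated graded free $S$-modules such that:
\begin{enumerate}
\item $G_i$ is generated in degrees between $0$ and $\kappa i$;
\item $G_0$ has rank $(\dim_kU)^r(erw^2-1)^p$;
\item $H_0(G_\bullet)=M$, $H_p(G_\bullet)=K$, and $H_i(G_\bullet)=0$ for $0<i<p$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\cV$ and all $\cP_i$ are flat over $\cO_A$, the complex $\cQ_\bullet=\cP_\bullet^{\otimes r}$ resolves $\cV^{\otimes r}$. We have $\cQ_0=\cO_A\otimes U^{\otimes r}\otimes S$, and $\cQ_i$ is a finite sum of sheaves $\Theta^{-l}\otimes S(-j)$ with $l\geq0$ and $0\leq j\leq\kappa i$.

By Proposition \ref{prop:slope} with $s=0$, each bundle $\cL\otimes\Theta^{-l}$ has cohomology only in degree $p$, and $\dim_kH^p(A,\cL)=(erw^2-1)^p$. Hence $G_\bullet=H^p(A,\cL\otimes\cQ_\bullet)$ is a complex of free modules satisfying (1) and (2).

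Form the \v Cech double complex of $\cL\otimes\cQ_\bullet$ for a finite affine cover of $A$. It is bounded in the \v Cech direction, so both spectral sequences converge. Each is concentrated in a single row or column, and comparing them gives isomorphisms of graded $S$-modules
\[
H_i(G_\bullet)\cong H^{p-i}(A,\cL\otimes\cV^{\otimes r}).
\]
Now (3) follows from Proposition \ref{prop:support}.
\end{proof}

To locate a generator of $K$ we use the recurrence of Sylvester \cite{Syl}.

\begin{lemma}\label{lem:sylvester}
In the situation of Setup \ref{set:module}, put $g_1=w^2+1$, $g_{i+1}=g_i^2-g_i+1$, and $\bg=(g_1,\dots,g_r)$. Then:
\begin{enumerate}
\item $\bg$ is admissible, $g_{i+1}\geq g_i+2w$, and $|\bg|-w\geq\frac14w^{2^r}$;
\item $\sum_{i=1}^r 1/g_i<1/w^2$;
\item if $\bu\neq\bg$ is admissible and $u_i\leq g_i$ for all $i$, then $\sum_{i=1}^r 1/u_i\geq1/w^2$.
\end{enumerate}
\end{lemma}

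\begin{proof}
Each $g_i$ is odd, $g_1>a$, and $g_{i+1}-g_i=(g_i-1)^2\geq2w$. Since $g_{i+1}-1\geq(g_i-1)^2$, we have $g_r>w^{2^r}$. As $a\leq w$ and $w^{2^r}\geq w^4\geq6w$, it follows that
\[
|\bg|-w\geq\tfrac12(g_r-a)-w\geq\tfrac12w^{2^r}-\tfrac32w\geq\tfrac14w^{2^r}.
\]
This proves (1). By induction on $i$,
\[
\frac1{w^2}-\sum_{j<i}\frac1{g_j}=\frac1{g_i-1}.
\]
Taking $i=r+1$ gives (2). Taking for $i$ the first index with $u_i<g_i$ gives (3).
\end{proof}

\begin{theorem}\label{thm:module}
The module $M$ of Setup \ref{set:module} has the following properties.
\begin{enumerate}
\item It is generated by at most $(\dim_kU)^r(erw^2)^p$ elements of degree $0$.
\item $t_i(M)\leq\kappa i$ for $0\leq i\leq p$.
\item $t_{p+1}(M)\geq\frac14w^{2^r}>2p+1$.
\item $H^0_\m(M)_j\neq0$ for $w$ consecutive integers $j\geq\frac14w^{2^r}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:complex}, the sequence $G_p\to\dots\to G_0\to M\to0$ is exact. This gives (1) and (2).

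By Proposition \ref{prop:support} and Lemma \ref{lem:sylvester}, $K_\bg$ is nonzero, and every component of $K$ of smaller fine degree vanishes. So $K$ has a minimal generator of degree $|\bg|$. The module $Z=\Ker(G_p\to G_{p-1})$ surjects onto $K$, and hence also has a minimal generator of this degree. Consider the exact sequence
\[
0\to\Tor_{p+1}^S(M,k)\to Z\otimes k\to G_p\otimes k .
\]
We have $|\bg|\geq\frac14w^{2^r}\geq w>2p+1$, so $G_p\otimes k$ vanishes in degree $|\bg|$. This proves (3).

For (4), let $\bu=(g_1,\dots,g_{r-1},g_r-2l)$ with $1\leq l\leq w$. By Lemma \ref{lem:sylvester}, $\bu$ is admissible, its largest entry is $u_r$, and $M_\bu\neq0$. For each $i$,
\[
\sum_{j\neq i}\frac1{u_j}\leq\sum_{j<r}\frac1{g_j}<\frac1{w^2}.
\]
So if $u_i$ alone is raised far enough, the resulting component of $M$ is zero. Thus a power of each variable of $S$ annihilates $M_\bu$, and $H^0_\m(M)$ is nonzero in degree $|\bu|=|\bg|-l$.
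\end{proof}

\section{Ideals with Linear Syzygies and Doubly Exponential Regularity}\label{sec:ideals}

In this section we trim along the modules of Theorem \ref{thm:module}. The cyclic case gives growth in the number of variables, and the linear case gives growth in the generating degree.

\begin{theorem}\label{thm:main}
Let $k$ be a field and let $p\geq1$. There are constants $c>0$ and $n_0$ with the following property. For all $d\geq2$ and $n\geq n_0$, there is an ideal $J\subseteq R=k[x_1,\dots,x_n]$ that satisfies $N_{d,p}$ and has
\[
t_{p+1}(R/J)\geq d^{\,2^{cn^\theta}},\qquad\text{where }\ \theta=\min\Big\{1,\frac{d-1}{2p}\Big\}.
\]
\end{theorem}

\begin{proof}
We use the cyclic case. Let $b=p+1+\dim_kW$ be the number of variables of $T$, and put
\[
C=ebw_0,\qquad w=w_0d,\qquad r=\Big\lfloor\frac{n^\theta}{64p^3C}\Big\rfloor,\qquad m=n-br,\qquad c=\frac1{128p^3C}.
\]
Then $m\geq n/2$. Since $\theta\geq1/(2p)$, we can choose $n_0$ independently of $d$ so that $r\geq2$, $r\geq cn^\theta$, and $m>2p$ whenever $n\geq n_0$.

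We apply Corollary \ref{cor:transfer} to $M$ with $s=p$. The conditions on the $t_i(M)$ hold by Theorem \ref{thm:module}. Since $S$ has $br$ variables,
\[
\dim_kM_p\leq(erw^2)^p(br)^p\leq(Crd)^{2p}.
\]
Put $\sigma=2p\theta=\min\{2p,d-1\}$. Vandermonde's identity and the inequality $\binom x\sigma\geq(x/\sigma)^\sigma$ for $x\geq\sigma$ give
\[
\binom{m+d-2}{d-1}\geq\binom{m-1}\sigma\binom{d-1}\sigma\geq\Big(\frac{(m-1)(d-1)}{\sigma^2}\Big)^{\sigma}\geq\Big(\frac{nd}{32p^2}\Big)^{2p\theta}.
\]
Either $\theta=1$ or $d\leq2p$, so $d^\theta\geq d/(2p)$. Hence
\[
\Big(\frac{nd}{32p^2}\Big)^{\theta}\geq\frac{n^\theta d}{64p^3}\geq Crd .
\]
So Corollary \ref{cor:transfer} applies. It gives an ideal $J$ in $br+m=n$ variables that satisfies $N_{d,p}$ and has
\[
t_{p+1}(R/J)\geq\tfrac14(w_0d)^{2^r}-p\geq w_0d^{2^r}-p\geq d^{2^r}.\qedhere
\]
\end{proof}

The case $d=2$ answers \cite[Question 1.1]{CKV}.

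\begin{cor}\label{cor:quadrics}
Let $k$ be a field and let $p\geq1$. There is $c>0$ such that, for all large $n$, there is an ideal $J_n\subseteq R=k[x_1,\dots,x_n]$ for which $R/J_n$ has a Betti table of the form
\[
\begin{array}{c|cccccc}
 &0&1&\cdots&p&p+1&\cdots\\ \hline
0&1&\cdot&\cdots&\cdot&\cdot&\cdots\\
1&\cdot&*&\cdots&*&*&\cdots\\
2&\cdot&\cdot&\cdots&\cdot&*&\cdots\\
\vdots&&&&&\vdots&\\
\delta&\cdot&\cdot&\cdots&\cdot&\beta&\cdots\\
\vdots&&&&&&\ddots
\end{array}
\]
with $\beta\neq0$ and $\delta\geq2^{2^{cn^{1/(2p)}}}-p-1$. In particular, $J_n$ satisfies $N_p$, and $\reg(R/J_n)/n\to\infty$. \qed
\end{cor}

\begin{remark}
For $d\geq2p+1$ we have $\theta=1$, and the bound $\reg J\leq(2d)^{2^{n-2}}$ shows that Theorem \ref{thm:main} is optimal up to the value of $c$. For $d\leq 2p$, and in particular for quadrics, we do not know whether $\theta$ is the best possible exponent when $p\geq2$.
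\end{remark}

\begin{theorem}\label{thm:fixedn}
Let $k$ be a field, let $p\geq1$, and let $n\geq3(p+1)$. There is $c>0$ such that, for all large $d$, some ideal $J\subseteq R=k[x_1,\dots,x_n]$ satisfies $N_{d,p}$ and has
\[
t_{p+1}(R/J)\geq c\,d^{\,2^{\lfloor n/(p+1)\rfloor-2}}.
\]
\end{theorem}

\begin{proof}
We use the linear case with $r=\lfloor n/(p+1)\rfloor-1\geq2$. Then $S$ has $(p+1)r$ variables, and $m=n-(p+1)r$ is at least $p+1$. Let $w$ be the largest even integer with
\[
(\dim_kW)^r(erw^2)^p\leq d^p/p!\,.
\]
For large $d$ we have $w\geq w_0$ and $w\geq c'\sqrt d$, where $c'>0$ does not depend on $d$. Since $d^p/p!\leq\binom{p+d-1}{d-1}\leq\binom{m+d-2}{d-1}$, Corollary \ref{cor:transfer} applies to $M$ with $s=0$. The resulting ideal has $t_{p+1}(R/J)\geq\frac14(c'\sqrt d)^{2^r}$.
\end{proof}

\section{A Regularity Bound in Terms of the First $p$ Syzygies}\label{sec:upper}

In this section we show that the exponent in Theorem \ref{thm:fixedn} has the correct shape. We follow the induction on general linear sections of Caviglia and Sbarra \cite{CS}. The new ingredient is Proposition \ref{prop:ci}, which lets us take a $p$th root at each stage.

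\begin{setup}\label{set:upper}
Let $1\leq p<n$ and $d\geq2$. Let $J$ be a nonzero proper homogeneous ideal of $R=k[x_1,\dots,x_n]$ with $t_i(R/J)\leq d+i-1$ for $1\leq i\leq p$, and let $F_\bullet$ be the minimal free resolution of $R/J$. For $0\leq j\leq n$ put
\[
B_{\langle j\rangle}=R/(J,x_{j+1},\dots,x_n),\qquad\rho_j=\max\{d,\ 1+\reg B_{\langle0\rangle},\ \dots,\ 1+\reg B_{\langle j\rangle}\}.
\]
Assume that $k$ is infinite and that the coordinates are general, so that the kernel of $x_j$ on $B_{\langle j\rangle}$ has finite length for each $j\geq 1$.

When $j$ is fixed, write $S=R/(x_{j+1},\dots,x_n)$, $B=B_{\langle j\rangle}$, $H=H^0_\m(B)$, and $X_\bullet=F_\bullet\otimes_RS$. Then $H_0(X_\bullet)=B$. For $i>0$ the module $H_i(X_\bullet)$ is the Koszul homology of $x_{j+1},\dots,x_n$ on $R/J$, which has finite length by the choice of coordinates.
\end{setup}

The next lemma is a standard variant of an argument of Gruson, Lazarsfeld, and Peskine \cite{GLP}.

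\begin{lemma}\label{lem:glp}
Let $\Lambda$ be a standard graded Cohen--Macaulay $k$-algebra of dimension $s$. Let $Y_\bullet$ be a bounded complex of finitely generated graded free $\Lambda$-modules. Suppose that $H_i(Y_\bullet)$ vanishes for $i<0$ and has finite length for $i>0$. Then for each $i\geq0$, the module $H^i_\m(H_0(Y_\bullet))$ is a subquotient of $Y_{s-i}\otimes H^s_\m(\Lambda)$.
\end{lemma}

\begin{proof}
Tensor $Y_\bullet$ with the \v Cech complex on generators of $\m$. Since $\Lambda$ is Cohen--Macaulay, the $i$th cohomology of the total complex is $H_{s-i}(Y_\bullet\otimes H^s_\m(\Lambda))$. The second page of the other spectral sequence has terms $H^i_\m(H_l(Y_\bullet))$. These vanish unless $l=0$, or $i=0$ and $l>0$. So all further differentials vanish, and for $i\geq0$ the $i$th cohomology is $H^i_\m(H_0(Y_\bullet))$.
\end{proof}

\begin{lemma}\label{lem:sections}
In the situation of Setup \ref{set:upper}, fix $1\leq j\leq n$. Then:
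\begin{enumerate}
\item $\rho_j=d$ if $j\leq p$;
\item $\reg(B/H)\leq\rho_{j-1}-1$;
\item $\dim_kH_t\leq\rho_1\cdots\rho_{j-1}$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\leq p$, Lemma \ref{lem:glp} applied to $X_\bullet$ gives $\End H^i_\m(B)\leq(d+j-i-1)-j$. Thus $\reg B\leq d-1$, which proves (1).

Put $\overline B=B/H$. Since $x_j$ is a nonzerodivisor on $\overline B$, there is an exact sequence
\[
0\to H/x_jH\to B_{\langle j-1\rangle}\to\overline B/x_j\overline B\to0 .
\]
The first term has finite length, so $\reg\overline B=\reg(\overline B/x_j\overline B)\leq\reg B_{\langle j-1\rangle}$. This proves (2).

Let $\lambda_j$ be the length of $H^0_\m(B_{\langle j\rangle})$. By the same sequence, $H$ is generated over $k[x_j]$ by at most $\lambda_{j-1}$ homogeneous elements, so $\dim_kH_t\leq\lambda_{j-1}$ for all $t$. As $H$ lives in degrees $0,\dots,\rho_j-1$, we get $\lambda_j\leq\rho_j\lambda_{j-1}$. Since $\lambda_0=1$, part (3) follows by induction.
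\end{proof}

\begin{prop}\label{prop:ci}
In the situation of Setup \ref{set:upper}, fix $j>p$. If $f_1,\dots,f_{j-p}\in S$ is a regular sequence of forms of degree $t$, then
\[
\End\big(H/(f_1,\dots,f_{j-p})H\big)\leq\rho_{j-1}+(j-p)(t-1).
\]
\end{prop}

\begin{proof}
Let $G_\bullet$ be the minimal free resolution of $B/H$ over $S$, and lift $B\to B/H$ to a morphism $X_\bullet\to G_\bullet$. As in Proposition \ref{prop:cone}, form the cone $Y_\bullet$ with $Y_i=X_i\oplus G_{i+1}$ for $i\geq-1$. Then
\[
H_{-1}(Y_\bullet)=0,\qquad H_0(Y_\bullet)=H,\qquad H_i(Y_\bullet)=H_i(X_\bullet)\quad(i>0).
\]
In particular, $Y_\bullet$ becomes split exact after localizing at any prime other than $\m$. By Lemma \ref{lem:sections}(2) and the hypothesis on $t_p(R/J)$, the module $Y_p$ is generated in degrees at most $\rho_{j-1}+p$.

The ring $\Lambda=S/(f_1,\dots,f_{j-p})$ is Cohen--Macaulay of dimension $p$, and $\End H^p_\m(\Lambda)=(j-p)t-j$. All homology of $Y_\bullet\otimes\Lambda$ has finite length. Since $Y_0\to Y_{-1}$ is a split surjection, $H_{-1}(Y_\bullet\otimes\Lambda)=0$ and $H_0(Y_\bullet\otimes\Lambda)=H\otimes\Lambda$. By Lemma \ref{lem:glp} with $i=0$, the module $H\otimes\Lambda$ is a subquotient of $Y_p\otimes H^p_\m(\Lambda)$. It therefore vanishes in degrees greater than $\rho_{j-1}+p+(j-p)t-j$.
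\end{proof}

\begin{prop}\label{prop:recursion}
In the situation of Setup \ref{set:upper}, for $p<j\leq n$ we have
\[
\rho_j\leq\rho_{j-1}+p(j-p)(\rho_1\cdots\rho_{j-1})^{1/p}.
\]
\end{prop}

\begin{proof}
We have $\reg B=\max\{\End H,\reg(B/H)\}$. By Lemma \ref{lem:sections}(2), we may assume that $H\neq0$, and it suffices to bound $\eta+1$, where $\eta=\End H$.

Put $L=\rho_1\cdots\rho_{j-1}$, and let $t\geq1$ be the least integer with $\binom{t+p}p>L$. Then $t^p/p!\leq\binom{t-1+p}p\leq L$, so $t\leq pL^{1/p}$. Choose a nonzero linear map $\xi\colon H_\eta\to k$ and put
\[
V=\{f\in S_t\mid\xi(fH_{\eta-t})=0\}.
\]
The space $S_t/V$ embeds in the dual of $H_{\eta-t}$. By Lemma \ref{lem:sections}(3), it has dimension less than $\binom{t+p}p$.

By Noether normalization, a standard graded algebra of dimension greater than $p$ has Hilbert function at least $\binom{t+p}p$ in degree $t$. Hence $\dim S/(V)\leq p$. As $k$ is infinite, $V$ contains a regular sequence $f_1,\dots,f_{j-p}$. The map $\xi$ vanishes on the degree $\eta$ part of $(f_1,\dots,f_{j-p})H$, so Proposition \ref{prop:ci} gives $\eta\leq\rho_{j-1}+(j-p)(t-1)$. Thus $\eta+1\leq\rho_{j-1}+(j-p)t$.
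\end{proof}

\begin{theorem}\label{thm:upper}
Let $k$ be a field, let $1\leq p<n$, and let $d\geq2$. If $J$ is a nonzero proper homogeneous ideal of $R=k[x_1,\dots,x_n]$ with $t_i(R/J)\leq d+i-1$ for $1\leq i\leq p$, then
\[
\reg J\leq(n^3d)^{(1+1/p)^{n-p-1}}.
\]
\end{theorem}

\begin{proof}
After extending $k$ and changing coordinates, we are in Setup \ref{set:upper}. For $j\geq p$ put $\mu_j=(\rho_1\cdots\rho_j)^{1/p}$. This sequence is nondecreasing, and $\mu_p=\rho_p=d$ by Lemma \ref{lem:sections}(1). For $p<j\leq n$, summing the inequalities of Proposition \ref{prop:recursion} gives
\[
\rho_j\leq d+\sum_{i=p+1}^jp(i-p)\mu_{i-1}\leq\big(1+p(n-p)^2\big)\mu_{j-1}\leq n^3\mu_{j-1}.
\]
Since $\mu_j=\mu_{j-1}\rho_j^{1/p}$, it follows that $n^3\mu_j\leq(n^3\mu_{j-1})^{1+1/p}$. Therefore
\[
\reg J\leq\rho_n\leq n^3\mu_{n-1}\leq(n^3d)^{(1+1/p)^{n-p-1}}.\qedhere
\]
\end{proof}

\begin{definition}
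Fix $k$. For $1\leq p<n$, let $\varepsilon(n,p)$ be the infimum of the real numbers $\varepsilon$ for which there is a constant $C$ such that $\reg J\leq Cd^\varepsilon$ for all $d$ and $J$ as in Theorem \ref{thm:upper}.
\end{definition}

\begin{cor}\label{cor:exponent}
For $n\geq3(p+1)$ we have
\[
2^{\lfloor n/(p+1)\rfloor-2}\leq\varepsilon(n,p)\leq\Big(1+\frac1p\Big)^{n-p-1},\qquad\text{and hence}\qquad\frac n{8p}\leq\log_2\varepsilon(n,p)\leq\frac{2n}p .
\]
If $p=p(n)$ varies with $n$, then $\varepsilon(n,p)$ is bounded if and only if $n/p$ is bounded. It is bounded by a power of $n$ if and only if $n/p=O(\log n)$.
\end{cor}

\begin{proof}
The first pair of inequalities follows from Theorems \ref{thm:fixedn} and \ref{thm:upper}. For the second pair, use $\lfloor x\rfloor-2\geq x/4$ for $x\geq3$, together with $p+1\leq2p$ and $\log_2(1+1/p)\leq2/p$. The last two assertions follow, since the upper bounds hold for all $p<n$, and $n/p<6$ when $n<3(p+1)$.
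\end{proof}

\section{Prime Ideals with Linear Syzygies}\label{sec:prime}

In this section we pass from a trimmed ideal $J\subseteq S[y]$ to the domain $S\oplus J$, which is modeled on the Rees-like algebras of \cite{MP}. A Veronese subring of bounded order then satisfies $N_p$, by estimates of the kind used in \cite{BCR}.

\begin{notation}
For a graded ring or module $B$, write $B^{(v)}=\bigoplus_jB_{jv}$. If $V$ is a finite-dimensional space of forms of degree $v$ acting on a graded module $N$, let $H_i(V;N)$ be the Koszul homology, with $\bigwedge^iV$ placed in degree $iv$. Put $\tau_i(V;N)=\End H_i(V;N)$. Note that
\begin{equation}\label{eq:veronese}
\Tor_i^{\Sym B_v}(B^{(v)},k)_j=H_i(B_v;B)_{jv}.
\end{equation}
\end{notation}

\begin{lemma}\label{lem:koszul}
Let $R$ be a polynomial ring, and let $V\subseteq V'\subseteq R_v$ be subspaces.
\begin{enumerate}
\item If $N$ is a finitely generated graded $R$-module, then
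\[\tau_i(V;N)\leq\max_{0\leq j\leq i}\{t_j(N)+\tau_{i-j}(V;R)\}.\]
\item If $N$ is a graded module over a graded subring of $R$ containing $V'$, then
\[\tau_i(V';N)\leq\max_{0\leq j\leq i}\{\tau_j(V;N)+(i-j)v\}.\]
\item $\tau_i(R_v;R)\leq i(v+1)+v-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), tensor the Koszul complex on $V$ with the minimal free resolution $G_\bullet$ of $N$. This shows that $H_i(V;N)$ is filtered by subquotients of the modules $G_j\otimes H_{i-j}(V;R)$. For (2), adjoin one form at a time and use the long exact sequence of Koszul homology. Part (3) is due to Green, and is proved in every characteristic in \cite[Corollary 3.7]{BCR}.
\end{proof}

\begin{setup}\label{set:prime}
Fix $p\geq1$, and put $d=2p+3$, $v=2d$, $D=p+3$, and $h=vD$. Use the cyclic case of Setup \ref{set:module} with $p+1$ in place of $p$, and with a fixed even integer $w\geq\max\{w_0,4h\}$. Let $r\geq2$ vary.

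By Theorem \ref{thm:module}(1), $\dim_kM_{p+1}=O(r^{2p+2})$. On the other hand, $\binom{m+d-2}{d-1}\geq m^{2p+2}/(2p+2)!$. So Corollary \ref{cor:transfer} applies with $s=p+1$ and with $m$ a constant multiple of $r$. We obtain a polynomial ring $R=S[y_1,\dots,y_m]$ in $n=O(r)$ variables and an ideal $J$ satisfying $N_{d,p+1}$, with $(y)^d\subseteq J\subseteq I=(y)^{d-1}$. Let $B$ be the subring $S\oplus J$ of $R$.
\end{setup}

\begin{prop}\label{prop:primeNp}
In the situation of Setup \ref{set:prime}, the ring $B^{(h)}$ is generated by $B_h$, and the kernel of $\Sym B_h\to B^{(h)}$ satisfies $N_p$.
\end{prop}

\begin{proof}
We first show that $B^{(v)}$ is generated by $B_v$. Write $B=S\oplus Z\oplus(y)^d$, where $Z$ is the part of $J$ of degree $d-1$ in the $y_i$. Since $J$ is generated in degree $d$, we have $Z_{jv}=S_{(j-1)v}Z_v$ for $j\geq1$. Next, take a monomial of degree $jv$ whose $y$-degree $t$ is at least $d$, and put $l=\lceil t/v\rceil$. Since $v=2d$, we have $ld\leq t\leq lv$. So the monomial is a product of $j$ monomials of degree $v$, of which $l$ lie in $(y)^d$ and the rest lie in $S$. This proves the claim, and it follows that $B^{(h)}$ is generated by $B_h$.

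Let $V=S_v\oplus k[y]_v\subseteq B_v$. By the K\"unneth formula and Lemma \ref{lem:koszul}(3), $\tau_i(V;R)\leq i(v+1)+2v-2$. The $R$-modules $J$ and $S=R/(y)$ both have $t_j\leq d+j$ for $j\leq p$. By Lemma \ref{lem:koszul}(1), both $\tau_i(V;J)$ and $\tau_i(V;S)$ are at most $i(v+1)+3v$ for $i\leq p$. The exact sequence of $B$-modules $0\to J\to B\to S\to0$ gives the same bound for $\tau_i(V;B)$, and Lemma \ref{lem:koszul}(2) gives it for $\tau_i(B_v;B)$.

Regard $B^{(v)}$ as a cyclic module over $R'=\Sym B_v$. Then $t_0(B^{(v)})=0$, and by \eqref{eq:veronese},
\[
t_i(B^{(v)})\leq2i+3\leq i(D+1)\qquad(1\leq i\leq p).
\]
Parts (1) and (3) of Lemma \ref{lem:koszul}, applied over $R'$, now give
\[
\tau_i(R'_D;B^{(v)})\leq i(D+1)+D-1<(i+2)D\qquad(i\leq p).
\]
The kernel of the surjection $R'_D\to B_h$ acts as zero on $B^{(v)}$, so $H_i(B_h;B^{(v)})$ is a direct summand of $H_i(R'_D;B^{(v)})$. By \eqref{eq:veronese} again, $t_i(B^{(h)})\leq i+1$ over $\Sym B_h$ for $i\leq p$. The kernel of $\Sym B_h\to B^{(h)}$ contains no linear forms, so it satisfies $N_p$.
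\end{proof}

\begin{theorem}\label{thm:prime}
Let $k$ be a field and let $p\geq1$. There is a constant $C$ with the following property. For every $r\geq2$ there are a polynomial ring $Q$ in at most $r^C$ variables and a homogeneous prime ideal $\mathfrak p\subseteq Q$ satisfying $N_p$ such that
\[
\deg(Q/\mathfrak p)\leq C^r\qquad\text{and}\qquad\reg(Q/\mathfrak p)>2^{2^r}.
\]
The ideal $\mathfrak p$ remains prime over every extension field of $k$.
\end{theorem}

\begin{proof}
In Setup \ref{set:prime}, put $Q=\Sym B_h$ and $\Gamma=B^{(h)}=Q/\mathfrak p$. By Proposition \ref{prop:primeNp}, $\mathfrak p$ satisfies $N_p$. Since $\Gamma$ is a $k$-subalgebra of $R$, it is a domain and remains one after any field extension. The ring $Q$ has at most $n^h$ variables. The space $R/B$ is a quotient of $R/(y)^d$, which has Krull dimension less than $n$. So the Hilbert polynomials of $\Gamma$ and $R^{(h)}$ have the same leading term, and $\deg\Gamma=h^{n-1}$. As $n=O(r)$, this gives both upper bounds.

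We have $I\cap B=J$, so $I/J$ is a $B$-submodule of $R/B$. By Corollary \ref{cor:transfer}(3) and Theorem \ref{thm:module}(4), $H^0_\m(I/J)$ is nonzero in $w$ consecutive degrees, all at least $\frac14w^{2^r}$. Since $w\geq4h$, one of these degrees has the form $jh$, and
\[
j\geq\frac{w^{2^r}}{4h}\geq w^{2^r-1}\geq2^{2^r}.
\]
Thus $H^0_{\Gamma_+}\big((R/B)^{(h)}\big)_j\neq0$. Consider the exact sequence of $\Gamma$-modules
\[
0\to\Gamma\to R^{(h)}\to(R/B)^{(h)}\to0 .
\]
Since $H^0_{\Gamma_+}(R^{(h)})=0$, we conclude that $H^1_{\Gamma_+}(\Gamma)_j\neq0$. Hence $\reg\Gamma\geq j+1$.
\end{proof}

\end{document}
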